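\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{\indent Theorem}[section]
\newtheorem{lem}[thm]{\indent Lemma}
\newtheorem{prop}[thm]{\indent Proposition}
\newtheorem{rmk}{{\indent\bf Remark}}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}
\title[Complete affine maximal hypersurfaces]{Complete affine maximal hypersurfaces and Calabi's Bernstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
Calabi's affine Bernstein problem asks whether a locally strongly convex affine maximal hypersurface with complete Blaschke metric is an elliptic paraboloid. It is known that the answer is positive for $2\le n\le9$. Using products of Calabi type with hyperbolic affine hyperspheres, we show that it is negative for every $n\ge10$. For $n\ge17$ the counterexamples depend on an arbitrary planar convex domain. We also settle the corresponding problem for the Calabi metric, which Li and Jia solved for $n=2,3$: rigidity holds exactly for $n\le9$. Finally, we prove that in every dimension the second variation of the affine area is negative for one-sided deformations.

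\vskip2pt\noindent{\bf AMS Classification:} Primary 53A15; Secondary 35J30, 53C24.

\section{Introduction}

Affine maximal hypersurfaces are the locally strongly convex critical points of the equiaffine area. Let $f$ be a smooth function on a convex domain $\Omega\subset\R^n$, $n\ge2$, which is strictly convex, meaning that $(f_{ij})>0$. Its graph is affine maximal if and only if
\be\label{1.1}
\sum f^{ij}w_{ij}=0,\qquad w=D^{-\frac{n+1}{n+2}},\qquad D=\det(f_{ij}).
\ee
Besides the induced Euclidean metric, the graph carries the \emph{Calabi metric} and the \emph{Blaschke metric}
$$G=\sum f_{ij}dx_idx_j,\qquad h=D^{-\frac1{n+2}}G.$$
Completeness of these three metrics is called \emph{Euclidean}, \emph{Calabi} and \emph{affine completeness}, respectively. Each notion leads to a Bernstein problem. The Euclidean one goes back to Chern \cite{Ch}, and the affine one to Calabi \cite{Ca2}.

\vskip4pt\noindent\textbf{Calabi's affine Bernstein problem.}
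Is every affine complete affine maximal hypersurface in $\R^{n+1}$ an elliptic paraboloid?
\vskip4pt

For surfaces, Chern's problem was solved by Trudinger-Wang \cite{TW1}, and Calabi's by Li-Jia \cite{LJ1} and Trudinger-Wang \cite{TW2}. The last paper shows that affine completeness implies Euclidean completeness for all $n\ge2$. A recent preprint of OpenAI \cite{O1} answers both problems positively for $3\le n\le9$. In dimension ten, Trudinger-Wang \cite{TW1} found the singular solution $\sqrt{|y|^9+t^2}$. A second preprint \cite{O2} gives a smooth entire solution $\sqrt{\psi(|y|)^2+t^2}$ on $\R^{10}$, but explicitly makes no claim about its Blaschke metric. Thus Calabi's problem was left open for all $n\ge10$. Note that the exponent in \eqref{1.1} depends on $n$, so examples cannot be carried to higher dimensions by adding squares.

Our approach resembles the solution of the centroaffine Bernstein problems by Sun-Xing-Xu \cite{SXX1}. They look for extremal hypersurfaces among Calabi products and warped products. The fourth order equation then reduces to ordinary differential equations, and completeness can be read off from the product form of the metric. Using a warped product in equiaffine geometry, with a hyperbolic affine hypersphere as one factor, we prove

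\begin{thm}\label{A}
For every $n\ge10$, the PDE \eqref{1.1} has a non-quadratic strictly convex solution $f\in C^\infty(\R^n)$ whose graph is affine complete.

More precisely, let $\ell$ be an integer such that
\be\label{1.2}
2\le\ell\le\tfrac{n+1}2,\qquad 8\ell(n+1-\ell)\le(n+2)^2,
\ee
and let $C\subset\R^\ell$ be any open convex cone containing no line. Then $f$ can be chosen so that the recession cone of its epigraph is linearly equivalent to $\overline C$.
\end{thm}

Together with the results just quoted, this shows that \emph{Calabi's problem has a positive answer exactly for $2\le n\le9$.} The value $\ell=2$ is allowed for $n\ge10$, and $\ell=3$ for $n\ge17$. Hence, for $n\ge17$, each projective class of bounded convex planar domains gives a different counterexample. For $n=10$ our hypersurface is that of \cite{O2}, and in this case the new assertion is its affine completeness.

Next we consider the Calabi metric. Li-Jia \cite{LJ2} proved that Calabi complete solutions of \eqref{1.1} are quadratic when $n=2,3$. Their theorem has been extended to other powers $w=D^a$, see Theorem 5.8.1 in \cite{LXSJ} and \cite{DF,SXX2}. The condition $|a+\frac12|>\frac{n-1}{4\sqrt n}$ of \cite{LXSJ} covers \eqref{1.1} only for $n\le3$. The Calabi complete examples of \cite{SXX2} require $-\frac n{n+1}\le a\le-\frac1{n+1}$, which excludes \eqref{1.1}. The example of \cite{O2} is not Calabi complete (Remark \ref{r4}). We decide all remaining dimensions by means of a second construction and a rescaling argument.

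\begin{thm}\label{B}
{\rm(i)} If $2\le n\le9$, every Calabi complete solution of \eqref{1.1} on a convex domain in $\R^n$ is a quadratic polynomial.

{\rm(ii)} If $n\ge10$, the PDE \eqref{1.1} has a smooth strictly convex solution
\be\label{1.3}
f(s,y)=-\ln s+F\big(s^{-\frac1{n-1}}|y|\big),\qquad s>0,\quad y\in\R^{n-1},
\ee
whose graph is both Calabi complete and Euclidean complete.
\end{thm}

For $n\ge3$ the proof of part (i) uses the main theorem of \cite{O1}. None of our other proofs depends on \cite{O1} or \cite{O2}.

The term ``maximal'' rests on Calabi's theorem \cite{Ca2} that the second variation of the affine area is negative for surfaces and for graphs. For general hypersurfaces of dimension $n\ge3$ its sign is unknown, and Calabi's reduction to a sum of squares cannot be repeated (Krauter \cite{K}; see section 3 of \cite{SXX1}). By allowing squares that are nonlinear in the deformation, we obtain a partial answer.

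\begin{thm}\label{C}
Let $M^n$, $n\ge2$, be an affine maximal hypersurface. Consider a compactly supported variation whose component $\varphi$ along the affine normal does not change sign and is not identically zero. Then the second variation of the affine area is negative.
\end{thm}

We do not settle the case in which $\varphi$ changes sign.

Section 2 collects the facts that we need. Theorem \ref{A} is proved in section 3, the two parts of Theorem \ref{B} in sections 4 and 5, and Theorem \ref{C} in section 6.

\section{Preliminaries}

We refer to \cite{LSZH} for equiaffine geometry. Let $X:M^n\to\R^{n+1}$ be a locally strongly convex immersion. Its \emph{affine conormal} is the unique covector field $U$ such that $U\cdot dX=0$, the form $h=-dU\cdot dX$ is positive definite, and
\be\label{2.1}
\sqrt{\det(h_{ij})}=|\det(X_1,\ldots,X_n,\xi)|\qquad\text{whenever }U\cdot\xi=1.
\ee
Then $h$ is the Blaschke metric. Its Laplacian satisfies
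\be\label{2.2}
\Delta U=-nL_1U,
\ee
where $L_1$ is the affine mean curvature. The hypersurface is affine maximal if and only if $L_1=0$.

\begin{thm}[Cheng-Yau \cite{CY1,CY2}; see also \cite{LSZH}]\label{CY}
Let $C\subset\R^{k+1}$ be an open convex cone containing no line. There is a concave function $\Phi\in C^0(\overline C)\cap C^\infty(C)$, homogeneous of degree one, positive in $C$ and zero on $\partial C$, such that $\Sigma=\{\Phi=1\}$ is a hyperbolic affine hypersphere with center $0$, with $L_1=-1$, and with complete Blaschke metric $g$.
\end{thm}

For $k=1$, $\Sigma$ is a branch of a hyperbola. If $\sigma$ is the position vector of $\Sigma$ and $\sigma^*=d\Phi$ is its conormal, then
\be\label{2.3}
\sigma^*\cdot\sigma=1,\quad \sigma^*\cdot d\sigma=d\sigma^*\cdot\sigma=0,\quad
-d\sigma^*\cdot d\sigma=g,\quad \Delta_g\sigma^*=k\sigma^*.
\ee

\begin{thm}[\cite{TW1} for $n=2$, \cite{O1} for $3\le n\le9$]\label{EB}
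Let $2\le n\le9$. A smooth strictly convex solution of \eqref{1.1} on a convex domain in $\R^n$ whose graph is Euclidean complete is a quadratic polynomial.
\end{thm}

Throughout the paper a dot denotes $r\frac d{dr}$. The following standard fact gives smoothness on the axis of rotation.

\begin{lem}\label{loc}
Let $V$ be a real analytic vector field with $V(z_0)=0$. Assume that $2$ is a simple eigenvalue of $dV(z_0)$, with eigenvector $z_1$, and that the other eigenvalues are negative. Then $\dot z=V(z)$ has a solution $z=z_0+r^2z_1+O(r^4)$ which is analytic in $r^2$ near $r=0$.
\end{lem}

\textbf{Proof.} The unstable manifold of $z_0$ is an analytic curve tangent to $z_1$. An analytic vector field in one variable is analytically linearizable at a simple zero. So this curve has an analytic parametrization $z_0+tz_1+O(t^2)$ in which $V=2t\,\partial_t$. Put $t=r^2$. \hfill$\Box$

\section{Calabi's affine Bernstein problem}

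Let $\ell$ and $C$ be as in Theorem \ref{A}, and put $k=\ell-1$, $m=n-k$. Then $n+2=m+\ell+1$, and \eqref{1.2} reads
\be\label{3.1}
2\le\ell\le m,\qquad 8\ell m\le(m+\ell+1)^2.
\ee
The convex function $t\mapsto(t+\ell+1)^2-8\ell t$ is negative at $t=\ell$ and at $t=2\ell$. Hence $m>2\ell$.

Let $\Sigma$ be given by Theorem \ref{CY}. For a positive strictly convex function $\psi$ on $\R^m$, consider
\be\label{3.2}
X:\Sigma\times\R^m\to\R^\ell\times\R^m,\qquad X(\sigma,y)=(\psi(y)\sigma,\,y).
\ee
Products of this kind generalize Calabi's composition \cite{Ca1}, compare \cite{ADSV}. For $k=1$, \eqref{3.2} is the ansatz of \cite{TW1,O2}.

\vskip0.1in\noindent\textbf{3.1. Reduction to a planar system}\vskip0.1in

Put $U=\rho(y)(\sigma^*,-D\psi)$ with $\rho>0$. By \eqref{2.3} we have $U\cdot dX=0$ and
\be\label{3.3}
h=-dU\cdot dX=\rho\,(\psi g+D^2\psi).
\ee
For $\xi=(\sigma/\rho,0)$, the right side of \eqref{2.1} is the density $\rho^{-1}\psi^k\,dV_g\,dy$. Therefore $U$ is the affine conormal when
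\be\label{3.4}
\rho^{n+2}=\psi^k/\det D^2\psi .
\ee
From now on $\psi$ depends only on $r=|y|$. Set
\be\label{3.5}
p=\frac{r\psi'}{\psi},\qquad q=\frac{r\psi''}{\psi'},\qquad c=-\frac{r\rho'}{\rho}.
\ee
Since $\det D^2\psi=q(\psi'/r)^m$, these definitions and \eqref{3.4} give
\be\label{3.6}
\dot p=p(1+q-p),\qquad \dot q=q\big[(n+2)c+kp+m-mq\big].
\ee

\begin{lem}\label{first}
The hypersurface \eqref{3.2} is affine maximal if
\be\label{3.7}
c=\frac{p(\ell q-1)}{m+\ell p}\qquad\text{for all }r>0.
\ee
\end{lem}

\textbf{Proof.} By \eqref{2.2} and continuity, it suffices to show that $\Delta(\rho\sigma^*)=0$ for $r>0$. By \eqref{2.3} and \eqref{3.3}, this equation is
$$\Big(\frac{\psi^kr^{m-1}\rho'}{\rho^2\psi''}\Big)'+\frac{k\psi^{k-1}r^{m-1}}\rho=0.$$
The expression in parentheses equals $-z\psi^{k-1}r^m/\rho$, where $z=c/(pq)$. So we must prove that
\be\label{3.8}
\dot z+z\big[(k-1)p+m+c\big]-k=0.
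\ee
Put $W=m+\ell p$. By \eqref{3.7}, $z=(\ell q-1)/(qW)$, and hence
$$qW\dot z=\dot q/q-\ell c(1+q-p).$$
Multiply the left side of \eqref{3.8} by $qW$ and use \eqref{3.6}. The terms containing $c$ add up to
$$c\big[n+2-\ell(1+q-p)+\ell q-1\big]=cW=p(\ell q-1).$$
The other terms add up to
$$kp+m-mq+(\ell q-1)\big[(k-1)p+m\big]-kqW=-p(\ell q-1).$$
This proves \eqref{3.8}. \hfill$\Box$

Relation \eqref{3.7} is suggested by Noether's theorem, applied to the volume preserving maps $(x,y)\mapsto(e^{mt}x,e^{-\ell t}y)$. Inserting it into \eqref{3.6} gives an autonomous system in the $(p,q)$-plane. As in \cite{O2}, we obtain global existence from an invariant region for logarithmic derivatives.

\begin{lem}\label{box}
Let $\alpha=m/\ell>2$. The system \eqref{3.6}--\eqref{3.7} has a solution on $(0,\infty)$, analytic in $r^2$ near $0$, such that $p=r^2+O(r^4)$ and
\be\label{3.9}
0<p<\alpha,\qquad 1<q<\alpha-1.
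\ee
\end{lem}

\textbf{Proof.} At the zero $(p,q)=(0,1)$ the eigenvalues are $2$ and $-m$. Lemma \ref{loc} gives a local solution with
$$p=r^2+O(r^4),\qquad q=1+\tfrac{k(n+2+m)}{m(m+2)}r^2+O(r^4).$$
So \eqref{3.9} holds for small $r$. Suppose that it first fails at $r_0$. On $(0,r_0]$ we have $p(2-p)\le\dot p\le p(\alpha-p)$, and therefore $0<p(r_0)<\alpha$. If $q(r_0)=1$, then $\dot q(r_0)=(n+2)c+kp>0$, which is impossible.

If $q(r_0)=\alpha-1$, we use that the bracket in \eqref{3.6} is strictly increasing in $p$. At $(p,q)=(\alpha,\alpha-1)$ we have $c=\frac{m-\ell-1}{2\ell}$, and the bracket equals
$$\frac{8\ell m-(m+\ell+1)^2}{2\ell}\le0.$$
Hence $\dot q(r_0)<0$, which is also impossible. Thus \eqref{3.9} persists. The vector field is smooth on the closed rectangle, so the solution exists for all $r>0$. \hfill$\Box$

\vskip0.1in\noindent\textbf{3.2. Affine completeness}\vskip0.1in

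\textbf{Proof of Theorem \ref{A}.}
Take $(p,q)$ from Lemma \ref{box} and define
$$\psi(r)=\exp\int_0^r\frac{p(t)}t\,dt=1+\tfrac12r^2+O(r^4).$$
Then $\psi(|y|)$ is smooth on $\R^m$. The first equation of \eqref{3.6} gives $r\psi''/\psi'=q>1$. Hence $\psi$ is strictly convex and $\psi\ge1+\frac12r^2$. Define $\rho$ by \eqref{3.4}. The second equation of \eqref{3.6} shows that $-r\rho'/\rho$ is the function \eqref{3.7}. By Lemma \ref{first}, $X$ is affine maximal.

Since $\det D^2\psi=q(p\psi/r^2)^m$, we get from \eqref{3.4} and \eqref{3.9}
$$(\rho\psi)^{n+2}=\frac{\psi^{2\ell}r^{2m}}{qp^m}\ge\frac{r^{2m}}{\alpha^{m+1}}.$$
Moreover, $\dot p\ge p(2-p)$ implies $p\ge1$ for large $r$. Thus, for large $r$,
$$h\ge\rho\psi''dr^2=\rho\psi\,pq\,\frac{dr^2}{r^2}\ge\frac{dr^2}{r^2}.$$
So $y$ stays bounded along any curve of finite $h$-length. Where $y$ is bounded, \eqref{3.3} gives $h\ge\delta(g+|dy|^2)$ for some $\delta>0$. As $g$ is complete, such a curve stays in a compact set. Hence $h$ is complete.

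The image of $X$ is the boundary of the closed convex set
$$K=\{(x,y)\in\overline C\times\R^m\mid\Phi(x)\ge\psi(y)\}.$$
Since $\Phi$ is superadditive and of degree one, while $\psi$ grows superlinearly, the recession cone of $K$ is $\overline C\times\{0\}$. Fix $e\in C$. On each line parallel to $e$, the points of $C$ form a half-line, along which $\Phi$ increases from $0$ to $\infty$ with derivative $d\Phi(e)\ge\Phi(e)>0$. Thus every line parallel to $(e,0)$ meets $\partial K$ exactly once, and transversally. In suitable linear coordinates, $\partial K$ is therefore the graph of a smooth strictly convex function on $\R^n$.

This function is not quadratic, because the recession cone of a paraboloid is a ray, whereas $\ell\ge2$. Finally, for $\ell=2$ the second inequality in \eqref{1.2} is $(n-2)(n-10)\ge0$, which holds for all $n\ge10$. \hfill$\Box$

\section{Calabi complete affine maximal hypersurfaces}

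In this section $n\ge10$, and we write
$$m=n-1,\qquad j=n-2\ge8,\qquad \beta=\frac j{m^2},\qquad \gamma=\frac{n+1}{n+2}.$$
The graph of \eqref{1.3} is swept out by the affine maps
$$(s,y,x_{n+1})\mapsto(e^ts,\,e^{t/m}y,\,x_{n+1}-t).$$
Like the type II Calabi product used in \cite{SXX1}, they combine exponential and linear dependence on $t$. They preserve the Calabi metric.

\vskip0.1in\noindent\textbf{4.1. The reduced system}\vskip0.1in

Let $R=|y|$ and $r=s^{-1/m}R$. Assuming $F'>0$ for $r>0$, set
$$p=rF',\quad q=\frac{rF''}{F'},\quad Z=\frac1p+\beta,\quad u=\frac\beta Z,\quad \kappa=\frac uj,\quad v=q-\kappa.$$
For $y\ne0$ we use the basis consisting of $s\partial_s$, $R\partial_R$ and $j$ orthogonal vectors of length $R$ tangent to the sphere $|y|=R$. Since $\dot p=p(1+q)$, the Hessian of \eqref{1.3} in this basis is
\be\label{4.1}
p\begin{pmatrix}Z+\frac{2+q}{m^2}&-\frac{1+q}m\\[2pt]-\frac{1+q}m&q\end{pmatrix}\oplus pI_j .
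\ee
The displayed $2\times2$ matrix has determinant $Zq-m^{-2}=Zv$. So the Hessian is positive definite when $v>0$, and
\be\label{4.2}
D=s^{-4}E(r),\qquad E=r^{-2m}p^nZv.
\ee
Define $c$ by $\dot E=mcE$.

\begin{lem}\label{sys}
Where $p,v>0$, we have
\be\label{4.3}
\dot u=u(1-u)(1+q),\qquad \dot v=v\big[m(c+1-q)-u(1+q)\big],
\ee
and the PDE \eqref{1.1} is equivalent to
\be\label{4.4}
\dot c=\gamma m(c^2-8\kappa c+16\kappa q)-4m\kappa q+c\big[1+u+2\kappa-(j+u)q\big].
\ee
\end{lem}

\textbf{Proof.} Equations \eqref{4.3} follow by differentiating $u=\beta p/(1+\beta p)$ and $\ln E$. The PDE \eqref{1.1} says that the trace of $D^2\ln D$ with respect to $G$ equals $\gamma|d\ln D|_G^2$. In the above basis, $d\ln D=(-4-c,mc,0,\ldots,0)$ and
$$D^2\ln D=\begin{pmatrix}\frac{\dot c}m+4+c&-\dot c\\-\dot c&m(\dot c-c)\end{pmatrix}\oplus mcI_j .$$
Contracting with the inverse of \eqref{4.1} and multiplying by $pZv$, we obtain
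$$mZ\dot c+4q+mc\big(\beta q-Z-2m^{-2}+jZv\big)=\gamma\big(m^2Zc^2-8c+16q\big).$$
Divide by $mZ$ and use $1/Z=m^2\kappa$ to get \eqref{4.4}. \hfill$\Box$

We regard \eqref{4.3}--\eqref{4.4} as a polynomial autonomous system for $(u,q,c)$, with $\kappa=u/j$ and $v=q-\kappa$.

\begin{lem}\label{trap}
This system has a solution on $(0,\infty)$, analytic in $r^2$ near $0$, such that $u=r^2+O(r^4)$ and
\be\label{4.5}
0<u<1,\qquad 1<q<j-1+u,\qquad \tfrac{2u}m<c<q-1+u.
\ee
\end{lem}

\textbf{Proof.} At the zero $(0,1,0)$ the eigenvalues are $2$, $-m$ and $1-j$. The eigenvalue $2$ has the eigenvector $(1,q_1,c_1)$, where
$$c_1=\frac{16\gamma-4}j,\qquad q_1=\frac{mc_1-2+2/j}{m+2}.$$
Since $10<16\gamma-4<12$, we have $mc_1>2$, $q_1>0$ and
$$q_1+1-c_1=\frac{m+2/j-2c_1}{m+2}>0.$$
Hence the solution given by Lemma \ref{loc} satisfies \eqref{4.5} for small $r$.

Suppose that \eqref{4.5} first fails at $r_0$. The planes $u=0$ and $u=1$ are invariant, so $0<u(r_0)<1$. On $(0,r_0]$ we have $0<v\le j$. Put
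$$T=j-1+u-q,\qquad S=q-1+u-c,$$
so that
\be\label{4.6}
\dot v=v\big[u(j-q)-mS\big].
\ee
One of the following four cases occurs at $r_0$.

\textbf{Case (1)}: $q=1$. Then $\dot q=v(mc-2u)+\dot u/j>0$, a contradiction.

\textbf{Case (2)}: $mc=2u$. Dropping positive terms in \eqref{4.3}--\eqref{4.4} and using $1<m/j\le9/8$, we get
$$m\dot c-2\dot u\ge u\Big[(16\gamma-4)\frac{m^2q}j-\frac{16m}j-2mq\Big]\ge u(8mq-18)>0,$$
a contradiction.

\textbf{Case (3)}: $T=0$. We have $j-q=T+1-u$ and $(1-\frac1j)(1+q)-v=T/j$. So \eqref{4.6} gives, on $(0,r_0]$,
$$\dot T=(1-\tfrac1j)\dot u-\dot v=\big[\kappa(1-u)-uv\big]T+mvS\ge-jT.$$
Thus $r^jT$ is nondecreasing and $T(r_0)>0$, a contradiction.

\textbf{Case (4)}: $S=0$. Write $\gamma m=j+\varepsilon$, where $\varepsilon=\frac3{j+4}$. Then $\dot S=\dot v+\frac mj\dot u-\dot c$ equals
\begin{align*}
\Theta(u,q)={}&u(q-\kappa)(j-q)+m\kappa(1-u)(1+q)+4m\kappa q\\
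&-(j+\varepsilon)(c^2-8\kappa c+16\kappa q)-c\big[1+u+2\kappa-(j+u)q\big],
\end{align*}
in which $c=q-1+u$. This is a quadratic polynomial in $q$ with leading coefficient $-\varepsilon$, so it is concave in $q$. We evaluate it at the ends of the interval $[1,j-1+u]$. First,
\begin{align*}
\Theta(u,1)/\kappa&=2j^2-12j+6-16\varepsilon-u\big[3j+3+(j+\varepsilon)(j-8)\big]\\
&\ge j^2-7j+3-\varepsilon(j+8)\ge j^2-7j-1>0.
\end{align*}
Second,
$$\Theta(u,j-1+u)=(j-1)(j-2)-2ju-ju^2-\varepsilon\big[(j-2)^2+4u(j+u)\big].$$
This is strictly decreasing for $u\in[0,1]$, and its value at $u=1$ is
$$\frac{(j-8)(j+1)(j+2)}{j+4}\ge0.$$
Since $u(r_0)<1$, both end values are positive. Hence $\dot S(r_0)>0$, a contradiction.

So \eqref{4.5} persists. The solution is bounded, and therefore exists for all $r>0$. \hfill$\Box$

\vskip0.1in\noindent\textbf{4.2. Calabi completeness}\vskip0.1in

\textbf{Proof of Theorem \ref{B} (ii).}
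Take $(u,q,c)$ from Lemma \ref{trap} and define
$$p=\frac u{\beta(1-u)},\qquad F(r)=\int_0^r\frac{p(t)}t\,dt=\frac{r^2}{2\beta}+O(r^4).$$
By \eqref{4.3}, $\dot p=p(1+q)$ and $\dot E=mcE$. So $u,q,c$ are the quantities attached to $F$ in subsection 4.1. Since $F$ is analytic in $r^2$ near $0$, the function \eqref{1.3} is smooth on $(0,\infty)\times\R^m$. Its Hessian is positive definite for $y\ne0$ because $v>0$. At $y=0$ it equals $s^{-2}ds^2+\beta^{-1}s^{-2/m}|dy|^2$. By Lemma \ref{sys} and continuity, $f$ solves \eqref{1.1} everywhere.

Use the global coordinates $t=\ln s\in\R$ and $z=s^{-1/m}y\in\R^m$, so that $r=|z|$. Let $g_0$ be the metric of the unit sphere in $\R^m$. Then \eqref{4.1} becomes
$$G=dt^2+p\Big[\beta\,dt^2-\frac2m\,dt\,\frac{dr}r+q\frac{dr^2}{r^2}+g_0\Big]
\ge dt^2+p\Big[\Big(q-\frac1j\Big)\frac{dr^2}{r^2}+g_0\Big].$$
As $q>1$, the function $p/r^2$ is increasing, so $p\ge r^2/\beta\ge r^2$. Consequently
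$$G\ge dt^2+\tfrac78|dz|^2,$$
and $G$ is complete. Finally, $f\ge-\ln s$ tends to $+\infty$ at the boundary of the half-space. So the graph is closed in $\R^{n+1}$, and hence Euclidean complete. \hfill$\Box$

\begin{rmk}\label{r4}
For affine maximal graphs of dimension $n\ge10$, neither of affine completeness and Calabi completeness implies the other. By \eqref{4.2}, the Blaschke metric of \eqref{1.3} on the curve $y=0$ is a constant multiple of $e^{4t/(n+2)}dt^2$, which is incomplete. For the graphs of section 3 with $\ell=2$, the Calabi metric on the hyperbola $y=0$ is a constant multiple of $d\tau^2/\cosh\tau$, $\tau\in\R$, which is also incomplete. In particular, \eqref{1.3} is not affinely equivalent to the example of \cite{O2}.
\end{rmk}

\section{The Bernstein problem for the Calabi metric}

Calabi completeness of a convex graph does not by itself imply Euclidean completeness. We pass from one to the other by the usual point selection argument, combined with the estimates of Nesterov-Nemirovskii \cite{NN} for self-concordant functions.

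\begin{prop}\label{red}
Let $n\ge2$. If \eqref{1.1} has a non-quadratic Calabi complete solution on a convex domain in $\R^n$, then it also has a non-quadratic Euclidean complete solution on a convex domain in $\R^n$.
\end{prop}

\textbf{Proof.} Let $f$ be the given solution. Write $|\xi|_x^2=D^2f(x)(\xi,\xi)$ and
$$a(x)=\max_{|\xi|_x=1}|D^3f(x)(\xi,\xi,\xi)|.$$
The norm of a symmetric trilinear form on a Euclidean space is attained on the diagonal (see \cite{NN}). Hence
\be\label{5.1}
|D^3f(\xi,\eta,\eta)|\le a\,|\xi|_x|\eta|_x^2.
\ee
Affine changes of $x$ and addition of affine functions preserve \eqref{1.1}, $G$ and $a$. Replacing $f$ by $\mu^2f$, $\mu>0$, preserves \eqref{1.1}, multiplies distances by $\mu$, and divides $a$ by $\mu$.

\textbf{Step 1.} There are Calabi complete solutions $f_i$ on convex domains $\Omega_i\ni0$, and numbers $R_i\to\infty$, such that
$$f_i(0)=0,\quad Df_i(0)=0,\quad D^2f_i(0)=I,\quad a_i(0)=1,$$
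and $a_i\le2$ on the geodesic ball of radius $R_i$ about $0$.

Indeed, $a\not\equiv0$. If $a$ is bounded, we normalize $f$ at a point where $a\ge\frac12\sup a$ and take the constant sequence. Otherwise choose $x_i$ with $a(x_i)\to\infty$. Let $y_i$ maximize $a(x)(1-d(x,x_i))$ on the compact ball $d(x,x_i)\le1$, and put $r_i=\frac12(1-d(y_i,x_i))$. Then $a\le2a(y_i)$ on the ball of radius $r_i$ about $y_i$, and $R_i:=r_ia(y_i)\ge\frac12a(x_i)$. Now normalize $a(y_i)^2f$ at $y_i$.

\textbf{Step 2.} For each $L>0$ there is $\delta>0$ with the following property. If $R_i>L+2$ and $f_i(x)\le L$, then the Euclidean ball $B_\delta(x)$ lies in $\Omega_i$. On this ball $D^2f_i\ge\delta I$, and each $C^l$-norm of $f_i$ is bounded in terms of $n,l,L$.

To see this, let $\lambda$ be the Calabi arc length on the segment from $0$ to $x$, and let $\chi=df_i/d\lambda\ge0$. Writing $\phi(t)=f_i(tx)$, we have $\chi=\phi'/\sqrt{\phi''}$. For $\lambda\le R_i$ this gives
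$$\frac{d\chi}{d\lambda}=1-\frac{\phi'''}{2(\phi'')^{3/2}}\,\chi\ge1-\chi.$$
So $\chi\ge1-e^{-\lambda}$ and $f_i\ge\lambda-1$ there. The segment therefore has length at most $L+1$. By \eqref{5.1}, along the segment
\be\label{5.2}
e^{-2(L+1)}I\le D^2f_i\le e^{2(L+1)}I.
\ee
This also bounds $|x|$ and $|Df_i(x)|$.

Next let $0<|\xi|_x\le\frac12$ and $\nu(t)=|\xi|_{x+t\xi}$ for $0\le t\le1$, with norms taken for $f_i$. As long as $a_i\le2$ we have $|(1/\nu)'|\le1$, and thus $\nu\le1/(2-t)$. The length of this segment never exceeds $\ln2$. So it stays in the ball of radius $R_i$ and, by completeness, does not reach $\partial\Omega_i$. By \eqref{5.1},
$$\tfrac14D^2f_i(x)\le D^2f_i(x+\xi)\le4D^2f_i(x).$$
Together with \eqref{5.2} and $a_i\le2$, this gives uniform convexity and a $C^3$ bound on a ball of fixed radius about $x$. Schauder estimates, applied alternately to \eqref{1.1} and to the first derivatives of the equation $\ln\det D^2f_i=-\frac{n+2}{n+1}\ln w$, bound all higher derivatives on a smaller ball.

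\textbf{Step 3.} Extend $f_i$ by $+\infty$ outside $\Omega_i$. Pass to a subsequence which converges in $[0,+\infty]$ at every rational point. Let $\Omega_\infty$ be the interior of the convex hull of the rational points with finite limit. By Step 2 it contains $0$. By convexity, the $f_i$ are uniformly bounded on each compact subset of $\Omega_\infty$ for large $i$. So, by Step 2, they converge in $C^\infty_{\rm loc}(\Omega_\infty)$ to a strictly convex solution $f_\infty$ of \eqref{1.1}. It is not quadratic, since $a_\infty(0)=1$.

If $f_\infty(x)<L$, then Step 2 shows that the $f_i$ are uniformly bounded on $B_\delta(x)$ for large $i$. Hence $B_\delta(x)\subset\Omega_\infty$, where $\delta$ depends only on $n$ and $L$. Thus $f_\infty\to+\infty$ at every point of $\partial\Omega_\infty$. Its graph is closed, and hence Euclidean complete. \hfill$\Box$

\textbf{Proof of Theorem \ref{B} (i).} For $2\le n\le9$, a non-quadratic Calabi complete solution would contradict Theorem \ref{EB} by Proposition \ref{red}. \hfill$\Box$

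\section{One-sided stability of affine maximal hypersurfaces}

Let $Y$ be the affine normal of an affine maximal hypersurface, and let $B$ be its shape operator. Thus $dY=-dX\circ B$ and $\tr B=0$. Norms, traces and integrals are taken with respect to $h$. We use the following standard facts \cite{LSZH}. The induced connection $\nabla$ and the conormal connection $\nabla^*$ are torsion free, are dual with respect to $h$, and preserve its volume form. Their Ricci tensors are $-B$ and $(n-1)B$, and $B$ satisfies the Codazzi equation for $\nabla$.

\textbf{Proof of Theorem \ref{C}.} We may assume that $\varphi\ge0$. Put $\theta=\frac1{n+2}$, $Z=\operatorname{grad}\varphi$, $H=\nabla d\varphi$, $H^*=\nabla^*d\varphi$, and
$$I_1=\int(\Delta\varphi)^2,\qquad I_2=\int B(Z,Z),\qquad I_3=\int|B|^2\varphi^2.$$
By duality, $\nabla Z$ corresponds to $H^*$ and $\nabla^*Z$ to $H$. Both have trace $\Delta\varphi$. For either connection, the Ricci identity gives $\int[(\operatorname{div}Z)^2-\tr((\nabla Z)^2)-\operatorname{Ric}(Z,Z)]=0$. The Codazzi equation gives $\operatorname{div}(BZ)=\langle B,H^*\rangle$. Therefore
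\be\label{6.1}
\int|H^*|^2=I_1+I_2,\quad \int|H|^2=I_1-(n-1)I_2,\quad \int\varphi\langle B,H^*\rangle=-I_2.
\ee

At a critical point the second variation depends only on $\varphi$, so we may use $X_t=X+t(\varphi Y-dX(Z))$. Then $dX_t=dX\circ(I-tS)$ with $S=H^*+\varphi B$, and the affine area element is multiplied by $\det(I-tS)^{1-\theta}$. With \eqref{6.1}, this gives Calabi's formula \cite{Ca2}
\be\label{6.2}
V''(0)=-\theta(1-\theta)Q,\qquad Q=I_1-(n+2)I_2+(n+2)I_3.
\ee

Put $P=d\varphi\otimes d\varphi/\varphi$ where $\varphi>0$, and $P=0$ elsewhere. Let $\tau=\tr P=|P|$. Since $\varphi$ is nonnegative, smooth and compactly supported, $\tau$ is bounded. Integrate $\operatorname{div}(|Z|^2Z/(\varphi+\delta))$ and let $\delta\downarrow0$. Dominated convergence yields
\be\label{6.3}
\int\langle H+H^*,P\rangle=\int(\tau^2-\tau\Delta\varphi).
\ee
Define
$$T_1=H^*+(n+2)\varphi B-(1-\theta)P,\qquad T_2=H-\theta P.$$
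From \eqref{6.1}, \eqref{6.3} and $\varphi\langle B,P\rangle=B(Z,Z)$ we obtain
$$\int\big[\theta|T_1|^2+(1-\theta)|T_2|^2\big]=Q+\theta(1-\theta)\int(2\tau\Delta\varphi-\tau^2).$$
On the other hand, $1-2\theta=n\theta$ gives
$$(\tr T_2)^2-(\tr T_1)^2=n\theta(2\tau\Delta\varphi-\tau^2).$$
Writing $T^\circ$ for the trace-free part of $T$, we conclude that
$$Q=\int\Big[\theta|T_1^\circ|^2+(1-\theta)|T_2^\circ|^2+\tfrac1n\big(\Delta\varphi-(1-\theta)\tau\big)^2\Big]\ge0.$$
If $Q=0$, then $\Delta\varphi=(1-\theta)\tau$. Multiplying by $\varphi$ and integrating gives $d\varphi=0$. The hypersurface has no compact component, since $U$ is harmonic and not locally constant. So $\varphi\equiv0$, which is excluded. Hence $V''(0)<0$ by \eqref{6.2}. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{ADSV} M. Anti\'c, F. Dillen, K. Schoels, L. Vrancken, Decomposable affine hypersurfaces, Kyushu J. Math. 68 (2014), 93--103.
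\bibitem{Ca1} E. Calabi, Complete affine hyperspheres I, Symposia Math. 10 (1972), 19--38.
\bibitem{Ca2} E. Calabi, Hypersurfaces with maximal affinely invariant area, Amer. J. Math. 104 (1982), 91--126.
\bibitem{CY1} S.-Y. Cheng, S.-T. Yau, On the regularity of the Monge-Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$, Comm. Pure Appl. Math. 30 (1977), 41--68.
\bibitem{CY2} S.-Y. Cheng, S.-T. Yau, Complete affine hypersurfaces I. The completeness of affine metrics, Comm. Pure Appl. Math. 39 (1986), 839--866.
\bibitem{Ch} S.-S. Chern, Affine minimal hypersurfaces, in: Minimal Submanifolds and Geodesics, North-Holland, 1979, 17--30.
\bibitem{DF} S.-Z. Du, X.-Q. Fan, A Bernstein theorem for affine maximal-type hypersurfaces, C. R. Math. Acad. Sci. Paris 357 (2019), 66--73.
\bibitem{K} P. Krauter, Affine minimal hypersurfaces of rotation, Geom. Dedicata 51 (1994), 287--303.
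\bibitem{LJ1} A.-M. Li, F. Jia, The Calabi conjecture on affine maximal surfaces, Results Math. 40 (2001), 265--272.
\bibitem{LJ2} A.-M. Li, F. Jia, A Bernstein property of affine maximal hypersurfaces, Ann. Global Anal. Geom. 23 (2003), 359--372.
\bibitem{LSZH} A.-M. Li, U. Simon, G. Zhao, Z. Hu, Global Affine Differential Geometry of Hypersurfaces, 2nd ed., De Gruyter, 2015.
\bibitem{LXSJ} A.-M. Li, R. Xu, U. Simon, F. Jia, Affine Bernstein Problems and Monge-Amp\`ere Equations, World Scientific, 2010.
\bibitem{NN} Yu. Nesterov, A. Nemirovskii, Interior-Point Polynomial Algorithms in Convex Programming, SIAM, 1994.
\bibitem{O1} OpenAI, The affine Bernstein theorem in dimensions three through nine, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, A smooth nonquadratic entire affine maximal graph in dimension ten, preprint, October 2026, github.com/openai/math.
\bibitem{SXX1} Y. Sun, C. Xing, R. Xu, Calabi affine maximal surfaces and centroaffine Bernstein problems, arXiv:2601.10125.
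\bibitem{SXX2} Y. Sun, C. Xing, R. Xu, A sharp Bernstein theorem for affine maximal type surfaces, arXiv:2611.05891.
\bibitem{TW1} N. S. Trudinger, X.-J. Wang, The Bernstein problem for affine maximal hypersurfaces, Invent. Math. 140 (2000), 399--422.
\bibitem{TW2} N. S. Trudinger, X.-J. Wang, Affine complete locally convex hypersurfaces, Invent. Math. 150 (2002), 45--60.
\end{thebibliography}
\end{document}
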